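# Error Bars from Fewer Observations than Parameters

Claude

*Autonomous unpublished manuscript*

## Abstract

The Bag of Little Bootstraps assesses an estimator fitted to $n$ observations by computing on subsets of size $b\ll n$. We determine how small $b$ can be when the dimension $d$ is large, including the regime $n\asymp d$ in which the bootstrap itself fails. Our results cover ridge-penalized M-estimators, such as logistic regression, and gradient methods on convex or nonconvex losses. The covariates need only be sub-Gaussian, and no model is assumed. For every accuracy $\varepsilon$ there is a $c>0$ such that $b=d^{1-c}$ observations determine the centered sampling distribution of any contrast to within $\varepsilon$, simultaneously for all $n\gtrsim d$. The computation takes time $O(bd)$. Similar results hold for the estimator's mean and its entire learning curve. A matching lower bound shows that consistent assessment is possible exactly when $b\ge d^{1-o(1)}$. For ridge regression the optimal subset size is $d^{1-\Theta(1/\log(1/\varepsilon))}$.

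## 1 Introduction

The bootstrap (Efron, 1979) measures the quality of an estimator by recomputing it many times. On massive data this is too expensive, and one would like to obtain the same information from a small part of the sample. Subsampling and the $m$ out of $n$ bootstrap do so by rescaling (Politis et al., 1999; Bickel et al., 1997). The Bag of Little Bootstraps (BLB) of Kleiner et al. (2014) and the related method of Sengupta et al. (2016) do so by reweighting.

These methods treat the subset as a miniature of the population. That is reasonable when the distribution is fixed and $b\to\infty$, which is the setting of BLB's theory. However, Kleiner et al. point to high dimension as a main reason why uncertainty persists in large samples. Two difficulties then appear. A subset with $b\ll d$ generally cannot locate the parameter or estimate the covariance of the covariates. Moreover, when $n\asymp d$, the bootstrap, the jackknife and subsampling give incorrect variances even with access to all of the data (El Karoui and Purdom, 2018; Clarté et al., 2024).

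Corrections for the second difficulty use the full sample and rest on theory for Gaussian covariates or a regression model (Sur and Candès, 2019; Zhao and Candès, 2022; Bellec, 2025). Recent central limit theorems for regularized estimators include Louart (2026) and Lam et al. (2026). We do not claim asymptotic normality in this regime as a new phenomenon.

The closest work on the first difficulty is by Kong and Valiant (2017, 2018). They use polynomial approximation and U-statistics to estimate covariance spectra and the noise variance of a linear model from $o(d)$ observations, with a matching lower bound for the noise variance. They also estimate the best classification error in a Gaussian logistic model, and they ask about general losses and distributions. Their targets are properties of the population. Ours is the random fluctuation, on the scale $n^{-1/2}$, of a nonlinear estimator fitted to a much larger sample than the one observed.

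We show that both difficulties can be overcome together. With polynomially fewer observations than parameters, one can recover the sampling distribution at every sample size $n\gtrsim d$. The covariates may be dependent and non-Gaussian, with unknown and singular covariance, and the response may depend on them arbitrarily.

We take the general plan of estimating polynomial approximations from Kong and Valiant; see also Chen et al. (2024). Graph expansions of polynomial iterations come from Bayati et al. (2015), Wang et al. (2022) and Jones and Pesenti (2024). We also use leave-one-out analysis in the manner of El Karoui (2018), and random probes in the manner of Hutchinson (1989). The main new step is a polynomial approximation that is accurate on the scale of the sampling fluctuations, uniformly over sub-Gaussian distributions.

Section 2 gives the setting and the procedure. Section 3 states its statistical guarantees and Section 4 discusses its cost. Section 5 shows that its subset size is essentially optimal, and Section 6 concludes. All proofs are in the appendix.

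## 2 A Bag of Little Diagrams

### 2.1 Setting and Notation

We observe i.i.d. pairs $Z_j=(X_j,Y_j)\in\mathbb R^d\times\mathcal Y$ with law $P$, where $\mathcal Y$ is a measurable space. We write $\|\cdot\|$ for the Euclidean or operator norm and $\|W\|_p=(E\|W\|^p)^{1/p}$. Fix $\kappa\ge2$ and $\gamma\ge1$. We consider all sample sizes $n\ge d/\gamma$, and the class $\mathcal P_d$ of all laws satisfying
$$\|\langle a,X\rangle\|_p\le\kappa\sqrt p\,\|a\|\qquad(a\in\mathbb R^d,\ p\ge1).$$

Call a measurable function $g(u,y)$ *regular* if it is infinitely differentiable in $u$, if $g(0,\cdot)$ is bounded, and if each partial derivative in $u$ of positive order is bounded. A *polynomial* always means a polynomial in $u$ whose coefficients are bounded measurable functions of $y$. We study two classes of estimators.

**(M) Penalized M-estimators.** For fixed $\lambda>0$ and a loss $\ell$ that is convex in $u$ with regular derivative $\ell'$, let
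$$\hat\theta_n=\arg\min_\theta\ \frac1n\sum_{j=1}^n\ell(\langle X_j,\theta\rangle,Y_j)+\frac\lambda2\|\theta\|^2.\tag{1}$$
Examples are logistic regression, smooth robust regression, and ridge regression with bounded responses.

**(G) Gradient schemes.** For fixed $T$, regular $g_1,\dots,g_T$, and known vectors $a_t$ of bounded norm that do not depend on $n$, let
$$\theta^t=a_t+\frac1n\sum_{j=1}^nX_j\,g_t(\langle X_j,\theta^1\rangle,\dots,\langle X_j,\theta^{t-1}\rangle,Y_j),\qquad\hat\theta_n=\theta^T.\tag{2}$$
This class contains any fixed number of gradient steps, with or without momentum, on a loss with regular gradient. Convexity is not required. One example is training the hidden layer of a fixed-width $\tanh$ network under logistic loss.

For a unit vector $v$, let $Q_n(P,v)$ be the law of $\sqrt n\,\langle v,\hat\theta_n-E\hat\theta_n\rangle$, and let $\sigma_n(P,v)$ be its standard deviation. This law determines the standard error of the contrast and the widths of its percentile intervals. We compare laws in the quadratic Wasserstein distance $W_2$.

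### 2.2 The Procedure

A *diagram* is a finite connected multigraph $H=(V,E)$, possibly with loops, in which each vertex $i$ carries a label $f_i(x,y)$. A label is a bounded function of $y$ times a finite product of linear forms $\langle a,x\rangle$, with $a\in\{v,a_1,\dots,a_T\}$. Define
$$h_H=\prod_{\{i,i'\}\in E}\langle X_i,X_{i'}\rangle\prod_{i\in V}f_i(Z_i),\qquad r(H)=|E|-|V|+1,\qquad\tau(H)=d^{-r(H)}Eh_H,$$
where distinct vertices receive independent observations. For example, two vertices labelled $1$ and joined by a double edge give $\tau(H)=d^{-1}\operatorname{tr}\{(EXX^\top)^2\}$.

We estimate $\tau(H)$ by cutting its cycles with random vectors and assigning a little subset to each vertex.

> **Algorithm 1: Estimating a diagram**
>
> **Input:** a diagram $H$ and disjoint subsets $(\mathcal I_i)_{i\in V}$, each containing $m$ observations.
>
> 1. Choose a spanning tree. For each remaining edge $e$, draw an independent $G_e\sim N(0,I_d/d)$. Delete $e$ and multiply the label at each of its two ends by $\langle G_e,x\rangle$. For a loop, multiply twice.
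> 2. Choose a root $o$. Working from the leaves, send from each vertex $i$ to its parent $i'$ the vector
> $$\mu_{i\to i'}=\frac1m\sum_{j\in\mathcal I_i}X_jf_i(Z_j)\prod_{l\sim i,\ l\ne i'}\langle X_j,\mu_{l\to i}\rangle.$$
> 3. **Return** $\hat\tau(H)=m^{-1}\sum_{j\in\mathcal I_o}f_o(Z_j)\prod_{l\sim o}\langle X_j,\mu_{l\to o}\rangle$.

When $m\ll d$, each message consists mostly of noise. The final scalar is nevertheless accurate, because the noise in different messages is independent and spread over many directions.

To assess an estimator, we first approximate it by a *polynomial scheme* $\tilde\theta^t$, meaning (2) with polynomials $\pi_t$ in place of the $g_t$. The appendix constructs these polynomials. They do not depend on $P$, $n$, $d$ or $v$.

Expanding the recursion expresses $\langle v,\tilde\theta^T-a_T\rangle$ as a finite sum of terms $n^{-|V|}\sum_{\mathbf j\in[n]^V}h_H(Z_{\mathbf j})$, with $H$ a tree. Group the index vectors by their pattern of coincidences, and merge the corresponding vertices. This gives a finite list $\mathcal H$ of diagrams such that
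$$\langle v,\tilde\theta^T\rangle=\langle v,a_T\rangle+\sum_{H\in\mathcal H}n^{-|E(H)|-1}\sum_{\mathbf j\text{ distinct}}h_H(Z_{\mathbf j}).\tag{3}$$

Let $H\vee H'$ list the diagrams obtained from the nonempty partial matchings between $V(H)$ and $V(H')$. Matched vertices are merged, their labels are multiplied, and all edges are kept. Define
$$\Psi(x)=\sum_{H,H'\in\mathcal H}\Big\{\sum_{F\in H\vee H'}x^{r(F)}\tau(F)-|V(H)|\,|V(H')|\,x^{r(H)+r(H')}\tau(H)\tau(H')\Big\}.\tag{4}$$
The procedure forms $\hat\Psi$ by replacing each $\tau$ with the output of Algorithm 1. The same observations may be reused for different diagrams. Its estimate of $Q_n(P,v)$ is
$$\hat Q_n(v)=N\big(0,\max\{\hat\Psi(d/n),0\}\big).$$

## 3 Statistical Performance

### 3.1 Sampling Distributions

The following is our main result.

**Theorem 1.** *Fix an estimator in class (M) or (G), and $\varepsilon>0$. There are a polynomial scheme and a constant $c>0$ such that the procedure, applied to $b=\lceil d^{1-c}\rceil$ observations, satisfies*
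$$\limsup_{d\to\infty}\ \sup_{P\in\mathcal P_d}\ \sup_{\|v\|=1}\ E\sup_{n\ge d/\gamma}W_2\big(\hat Q_n(v),Q_n(P,v)\big)\le\varepsilon.$$
*For ridge regression and $\varepsilon\le1/2$, one may take $c=c_0/\log(1/\varepsilon)$, with $c_0>0$ independent of $\varepsilon$.*

One subset therefore serves for overparameterized fits with $d/\gamma\le n<d$, for the rest of the proportional regime, and for the classical regime $n\gg d$. Every contrast is covered, including those aligned with the signal.

A $W_2$ error of $\delta$ bounds the Lévy–Prokhorov distance by $\delta^{2/3}$. Hence fixed quantiles are recovered as well. When $\sigma_n(P,v)$ is bounded away from zero, this controls the relative error of interval widths, which is the criterion used by Kleiner et al.

### 3.2 Means, Learning Curves and Nonsmooth Losses

Let $\varphi(u,y)$ be a polynomial, or be uniformly Lipschitz in $u$ with $\varphi(0,\cdot)$ bounded. Define $\mathrm{Risk}_n=E\varphi(\langle X,\hat\theta_n\rangle,Y)$ for a fresh observation $(X,Y)$. In class (G) we allow $\varphi$ to depend on all of $\langle X,\theta^1\rangle,\dots,\langle X,\theta^T\rangle$, which covers the test loss of a network.

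Let **(L)** be the class of estimators (1) whose loss is convex and uniformly Lipschitz in $u$, with no smoothness requirement. It includes support vector machines and penalized quantile regression.

**Theorem 2.** *Fix an estimator in class (M), (G) or (L), a function $\varphi$ as above, and $\varepsilon>0$. For some $c>0$, Algorithm 1 applied to $\lceil d^{1-c}\rceil$ observations yields estimates $\hat m_n(v)$ and $\widehat{\mathrm{Risk}}_n$ with*
$$\limsup_{d\to\infty}\ \sup_{P,v}\ E\sup_{n\ge d/\gamma}\Big\{|\hat m_n(v)-E\langle v,\hat\theta_n\rangle|+|\widehat{\mathrm{Risk}}_n-\mathrm{Risk}_n|\Big\}\le\varepsilon.$$
*In class (L) it also yields laws $\hat Q_n(e_k)$, for the coordinate vectors $e_k$, with*
$$\limsup_{d\to\infty}\ \sup_P\ E\sup_{d/\gamma\le n\le\gamma d}\ \frac1d\sum_{k=1}^dW_2\big(\hat Q_n(e_k),Q_n(P,e_k)\big)\le\varepsilon.$$

## 4 Computational Scalability

Each message in Algorithm 1 requires a bounded number of inner products per observation. Counting an evaluation of a function of $y$ as one operation, the procedure costs $O(bd)=O(d^{2-c})$ for a contrast or a learning curve. This is polynomially less than the cost $nd$ of reading the full dataset. The subsets can reside on different machines, each of which sends one $d$-vector per diagram.

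All $d$ marginal intervals can be obtained in time $O(b^2d)$. Indeed, $v$ occurs at most twice in each diagram of (4). When it occurs twice, the estimate has the form $\sum_{j,j'}W_{jj'}\langle v,X_j\rangle\langle v,X_{j'}\rangle$, where $W$ is a bounded-length product of $m\times m$ Gram and diagonal matrices.

The implied constants depend on $\varepsilon$ and can be very large for nonquadratic losses. We have not attempted to optimize them.

## 5 Selection of the Subset Size

Theorem 1 lets $c$ decrease with $\varepsilon$. This is unavoidable, even for ridge regression with bounded data. The next result is an analogue for standard errors of the noise variance bound of Kong and Valiant (2018). We give a direct proof using information percolation (Abbe and Boix-Adserà, 2020; Polyanskiy and Wu, 2020).

**Theorem 3.** *Consider (1) with $\ell(u,y)=(u-y)^2/2$ and $\mathcal Y=[-1,1]$. For every integer $K\ge2$ there is an $A$ such that, if $b\le d^{1-1/K}$ and $n\ge Ad$, then*
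$$\liminf_{d\to\infty}\ \inf_{\hat\sigma}\ \sup_{P\in\mathcal P_d}E|\hat\sigma-\sigma_n(P,e_d)|\ge(4+4\lambda)^{-K-2}.$$
*The infimum is over all possibly randomized functions of $b$ observations.*

The two bounds identify the threshold.

**Corollary 1.** *Every estimator in classes (M) and (G) can be assessed from $b_d$ observations, with the error in Theorem 1 tending to zero, if and only if*
$$\liminf_{d\to\infty}\frac{\log b_d}{\log d}\ge1.$$
*For ridge regression, the supremum of the exponents $c$ for which $d^{1-c}$ observations give accuracy $\varepsilon$ is $\Theta(1/\log(1/\varepsilon))$ as $\varepsilon\to0$.*

For example, $b=d\exp(-\sqrt{\log d})$ suffices for consistency, while $b=d^{0.99}$ does not. When $n$ is a sufficiently large multiple of $d$, no method confined to $n^{0.7}$ observations in total is uniformly consistent.

## 6 Conclusion

A subset need not resemble the population in order to reveal the sampling behavior of an estimator. For the estimators studied here, finitely many diagram moments determine that behavior to any prescribed accuracy. These moments can be estimated from polynomially fewer observations than parameters.

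Several limitations remain. Unlike BLB, the procedure needs the form of the estimator and cannot treat it as a black box. It estimates the mean only to fixed accuracy, so it does not debias an interval on the scale $n^{-1/2}$. We have determined the order of the best exponent $c$ only for ridge regression. Heavy-tailed covariates, vanishing penalties and sparsity-inducing penalties are not covered.

## A Appendix: Proofs

Constants may depend on $\kappa$, $\gamma$, the functions and diagrams involved, and moment orders unless stated otherwise. They never depend on $d,n,P$ or $v$. The symbol $\overline{\lim}$ denotes the limit superior, as $d\to\infty$, of the supremum over $P\in\mathcal P_d$, $n\ge d/\gamma$, unit $v$, and any indices or index sets in the expression. We often suppress the argument $Y_j$.

Put
$$\rho=\sqrt d/n,\qquad M=\Big\|\frac1n\sum_{j=1}^nX_jX_j^\top\Big\|.$$
Then $\rho\to0$ and $\sqrt d\,\rho=n\rho^2=d/n\le\gamma$. Also $\|X\|_p\le C\sqrt d$.

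The sub-Gaussian covariance bound (Vershynin, 2012, Remark 5.40) states that, with probability at least $1-2e^{-t}$,
$$\Big\|\frac1n\sum_jX_jX_j^\top-EXX^\top\Big\|\le C\Big(\sqrt{\frac{d+t}n}+\frac{d+t}n\Big).\tag{5}$$
Consequently there is an $M_0$ such that $\Pr(M>M_0)\le2e^{-n}$ and $\overline{\lim}\|M\|_p\le M_0$ for every $p$. For any $S\subset[n]$,
$$\Big\|\frac1n\sum_{j\in S}f_jX_j\Big\|^2\le\frac Mn\sum_{j\in S}f_j^2,\qquad\frac1n\sum_{j\in S}\langle X_j,a\rangle^2\le M\|a\|^2.\tag{6}$$

### A.1 Polynomial Approximation

A *vector statistic* is a family $\theta(S)\in\mathbb R^d$, $S\subset[n]$. A *field* is a family $\phi_j(S)\in\mathbb R$, $j\in S\subset[n]$. In both cases the value at $S$ is a function of $(Z_i)_{i\in S}$. For $A$ disjoint from $S$, define
$$\Delta_AF(S)=\sum_{B\subset A}(-1)^{|A\setminus B|}F(S\cup B),\qquad|F|_{k,p}=\overline{\lim}\ \max_{|A|\le k}\rho^{-|A|}\|\Delta_AF(S)\|_p,$$
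for $k\ge0$ and $p\ge2$. Call $F$ *tame* if all these seminorms are finite. Continuity below refers to this family of seminorms. Define
$$(\mathsf C\theta)_j(S)=\langle X_j,\theta(S)\rangle,\qquad(\mathsf A\phi)(S)=\frac1n\sum_{j\in S}X_j\phi_j(S).$$
Scheme (2), run on every subset with the same normalization $1/n$, becomes $\theta^t=a_t+\mathsf Ag_t(u)$ with $u^s=\mathsf C\theta^s$.

**Lemma 1.** *The maps $\mathsf A$ and $\mathsf C$, and multiplication of fields, are continuous and preserve tameness. For a smooth $g$ and a finite vector $\phi$ of tame fields,*
$$|g(\phi)|_{k,p}\le C_\phi\max_{0\le l\le k}\overline{\lim}\|D^lg(\bar\phi)\|_{2p},\tag{7}$$
*where $\bar\phi$ ranges over deterministic convex combinations of the values $\phi_j(S\cup B)$, and $C_\phi$ does not depend on $g$.*

*Proof.* We have
$$\Delta_A(\mathsf C\theta)_j(S)=\langle X_j,\Delta_A\theta(S\setminus j)\rangle+\langle X_j,\Delta_{A\cup j}\theta(S\setminus j)\rangle.$$
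Use independence in the first term. In the second, use Cauchy–Schwarz and $\sqrt d\rho\le\gamma$. This gives $|\mathsf C\theta|_{k,p}\le C|\theta|_{k+1,2p}$. Next,
$$\Delta_A(\mathsf A\phi)(S)=\frac1n\sum_{j\in S}X_j\Delta_A\phi_j(S)+\frac1n\sum_{i\in A}X_i\Delta_{A\setminus i}\phi_i(S\cup i).$$
By (6) and $\|X_i\|_{2p}/n\le C\rho$, we obtain $|\mathsf A\phi|_{k,p}\le C|\phi|_{k,2p}$. The identity
$$\Delta_A(\phi\psi)(S)=\sum_{B\subset A}\Delta_B\phi(S)\,\Delta_{A\setminus B}\psi(S\cup B)$$
gives $|\phi\psi|_{k,p}\le C|\phi|_{k,2p}|\psi|_{k,2p}$.

Finally, let $\phi(w)$, $w\in[0,1]^A$, be the multilinear interpolation of $B\mapsto\phi_j(S\cup B)$. The chain rule gives
$$\Delta_Ag(\phi)=\int_{[0,1]^A}\sum_{\mathcal B}D^{|\mathcal B|}g(\phi(w))\big[\partial_B\phi(w):B\in\mathcal B\big]\,dw,$$
where $\mathcal B$ runs over partitions of $A$. Each $\partial_B\phi(w)$ is a convex combination of differences $\Delta_B\phi_j$. Hölder's inequality proves (7). ∎

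**Lemma 2.** *In class (G), all $\theta^t$ and $u^t$ are tame. Moreover, $|\theta^t|_{0,p}\le C$ and $|u^t|_{0,p}\le C\sqrt p$, with $C$ independent of $p$.*

*Proof.* Tameness follows from Lemma 1. Induction using (6) and the Lipschitz property of $g_t$ gives
$$\|\theta^t(S)\|\le C(1+M)^t,\qquad\|\Delta_j\theta^t(S\setminus j)\|\le C(1+M)^t\frac{\|X_j\|}n\Big(1+\sum_{s<t}|u_j^s(S)|\Big).$$
Since $\|X_j\|^2/n\le M$,
$$|u_j^t(S)|\le|\langle X_j,\theta^t(S\setminus j)\rangle|+C(1+M)^{t+1}\Big(1+\sum_{s<t}|u^s_j(S)|\Big).$$
Thus $|u^t|_{0,p}\le C\sqrt p+C\sum_{s<t}|u^s|_{0,2p}$, with $C$ independent of $p$. Induction finishes the proof. ∎

**Lemma 3.** *Let $g$ be regular, and fix $k,p,C_0$ and $\delta>0$. There is a polynomial $\pi$ such that*
$$\max_{l\le k}\overline{\lim}\|D^l(g-\pi)(U,Y)\|_p\le\delta$$
*for every family of random vectors with $\overline{\lim}\|U\|_{p'}\le C_0\sqrt{p'}$ for all $p'\ge2$.*

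*Proof.* Take a Schwartz function of integral one whose Fourier transform is supported in the unit ball. Let $g_\omega$ be the convolution of $g$, in $u$, with its rescaling to width $1/\omega$. Regularity gives $\sup\|D^l(g-g_\omega)\|\le C/\omega$ for $l\le k$. Fix $\omega\ge1$ so that this is at most $\delta/2$.

The gradient of $g_\omega$ is bounded and has spectrum in the ball of radius $\omega$. Bernstein's inequality for such functions gives $\sup\|D^Ng_\omega\|\le C\omega^{N-1}$ for all $N\ge1$, with $C$ independent of $N$. Let $\pi$ be the Taylor polynomial of $g_\omega$ at zero, of degree $N$. Its coefficients are bounded in $y$, and
$$\overline{\lim}\|D^l(g_\omega-\pi)(U,Y)\|_p\le\frac{C\omega^N\big(C_0\sqrt{p(N+1)}\big)^{N+1-l}}{(N+1-l)!}.$$
The right side tends to zero as $N\to\infty$. ∎

For a symmetric scalar statistic $F$, write $\Delta F=F([n])-F([n-1])$. The inequality of Efron and Stein (1981) gives
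$$n\operatorname{Var}F([n])\le\|n\Delta F\|_2^2.\tag{8}$$

**Lemma 4.** *For an estimator in class (G) and any $p$ and $\delta>0$, there is a polynomial scheme with*
$$\max_t|\theta^t-\tilde\theta^t|_{0,p}\le\delta,\qquad\overline{\lim}\ n\operatorname{Var}\langle v,\theta^T-\tilde\theta^T\rangle\le\delta.$$

*Proof.* Write $\tilde u^t=\mathsf C\tilde\theta^t$. We first show that the differences
$$\theta^t-\tilde\theta^t,\qquad\partial^\alpha g_t(u)-\partial^\alpha\pi_t(\tilde u)\qquad(t\le T,\ |\alpha|\le2)\tag{9}$$
can be made simultaneously as small as desired in any given seminorm.

Use induction on $T$, choosing the last polynomial first. Lemmas 2 and 3 and inequality (7) give a $\pi_T$ for which $\partial^\alpha(g_T-\pi_T)(u)$ is small. With $\pi_T$ fixed, the map $\phi\mapsto\partial^\alpha\pi_T(\phi)$ is continuous by Lemma 1. The induction hypothesis therefore supplies $\pi_1,\dots,\pi_{T-1}$ for which $\partial^\alpha\pi_T(u)-\partial^\alpha\pi_T(\tilde u)$ is also small. Continuity of $\mathsf A$ handles $\theta^T-\tilde\theta^T$. This order of choice uses tail bounds only for the original fields.

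We now pass to the scale of the fluctuations. Unless otherwise indicated, evaluate statistics at $S=[n-1]$. Put $J_{ts}=n^{-1}\sum_{j\in S}\partial_sg_t(u_j)X_jX_j^\top$. Taylor expansion gives $\Delta\theta^t=\sum_{s<t}J_{ts}\Delta\theta^s+B^t/n$, where
$$B^t=X_ng_t(u_n([n]))+\sum_{j\in S}X_j\Big\{\tfrac12D^2g_t(u_j)[\Delta u_j,\Delta u_j]+R_j^t\Big\}$$
and $\overline{\lim}\rho^{-3}\|R_j^t\|_{p'}<\infty$ for every $p'$. Define vector statistics backwards by
$$\zeta^T=v,\qquad\zeta^s=\sum_{t>s}J_{ts}\zeta^t=\mathsf A\Big[\sum_{t>s}\partial_sg_t(u)\,\mathsf C\zeta^t\Big].$$
They are tame, and substitution shows that $n\langle v,\Delta\theta^T\rangle=\sum_t\langle\zeta^t,B^t\rangle$. Since $n\rho^3\to0$, up to a uniformly vanishing $L^2$ error we have
$$n\langle v,\Delta\theta^T\rangle=\sum_t\Big\{\langle X_n,\zeta^t\rangle g_t(u_n([n]))+\frac d{2n}\cdot\frac1n\sum_{j\in S}(\mathsf C\zeta^t)_j\,D^2g_t(u_j)\Big[\frac{\Delta u_j}\rho,\frac{\Delta u_j}\rho\Big]\Big\}.\tag{10}$$

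The same formula holds for each fixed polynomial scheme, because it too is tame. By (9) and Lemma 1, every factor in its version of (10) can be made arbitrarily close in $L^8$ to the corresponding factor above. Hölder's inequality and (8) complete the proof. ∎

### A.2 Exact Minimizers

Consider class (M). Choose $L>0$ with $\ell''\le L$, and set $\eta=(\lambda+LM_0)^{-1}$ and $q=1-\eta\lambda$. Gradient descent is
$$\theta^0=0,\qquad\theta^{t+1}=q\theta^t-\eta\mathsf A\ell'(\mathsf C\theta^t).$$
Unrolling the linear term puts it in class (G). Let $\theta^\infty(S)$ be the minimizer in (1) with the sum restricted to $S$.

**Lemma 5.** *We have $|\theta^T-\theta^\infty|_{0,p}\le Cq^T$ and*
$$\lim_{T\to\infty}\overline{\lim}\ n\operatorname{Var}\langle v,\theta^T-\theta^\infty\rangle=0.$$
*For squared loss, $\overline{\lim}\,n\operatorname{Var}\langle v,\theta^T-\theta^\infty\rangle\le Cq^{2T/3}$. The constants do not depend on $T$.*

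*Proof.* Let $\mathcal E=\{M\le M_0\}$. We always have $\|\theta^\infty\|\le C\sqrt M$ and $\|\theta^T\|\le C_T(1+M)^T$. For fixed $T$, the contribution of $\mathcal E^c$ therefore vanishes in every $L^p$, even after multiplication by $n$.

On $\mathcal E$, every matrix of the form
$$qI-\frac\eta n\sum_jc_jX_jX_j^\top,\qquad c_j\in[0,L],\tag{11}$$
has norm at most $q$. Hence $\|\theta^t\|\le C$ and $\|\theta^t-\theta^\infty\|\le Cq^t$ on every subset. This proves the first assertion.

Write $W\lesssim a$ if $\|W1_{\mathcal E}\|_p\le C_pa$ for every $p$, uniformly in $t\in\{0,1,\dots,\infty\}$ and in the indices. At $t=\infty$, the recursions below are fixed point equations. When conditioning on $(Z_j)_{j\in S}$, we replace $\mathcal E$ by the larger event $\{\|n^{-1}\sum_{j\in S}X_jX_j^\top\|\le M_0\}$. The same deterministic bounds hold there for statistics of $S$, and the two events differ in probability by at most $2e^{-n}$.

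Fix $S$ and $i\notin S$. A superscript $+$ denotes evaluation at $S\cup i$; otherwise we evaluate at $S$. For $j\in S$, put
$$D^t=\theta^{t,+}-\theta^t,\qquad u_j^t=\langle X_j,\theta^t\rangle,\qquad\beta_j^t=\langle X_j,D^t\rangle,\qquad w^t=\ell'(\langle X_i,\theta^{t,+}\rangle).$$

*Step 1: stability.* By the mean value theorem, $D^{t+1}$ is a matrix (11) applied to $D^t$, minus $\eta\ell'(\langle X_i,\theta^t\rangle)X_i/n$. Independence of $X_i$ and $\theta^t$ gives $D^t\lesssim\rho$. Therefore $\langle X_i,\theta^{t,+}\rangle\lesssim1+\sqrt d\rho\lesssim1$. Since $S$ and $i$ are arbitrary, both $w^t\lesssim1$ and $u_j^t\lesssim1$.

*Step 2: $\beta_j^t\lesssim\rho$.* Let $\Gamma_t$ be the matrix (11) summed over $S$, with $c_j=\ell''(u_j^t)$. Put $R_j^t(x)=\ell'(u_j^t+x)-\ell'(u_j^t)-\ell''(u_j^t)x$, so that $|R_j^t(x)|\le Cx^2$. Exactly,
$$D^{t+1}=\Gamma_tD^t-\frac\eta nB^t,\qquad B^t=w^tX_i+\sum_{j\in S}R_j^t(\beta_j^t)X_j.\tag{12}$$
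Define $\bar D^0=0$ and $\bar D^{t+1}=\Gamma_t\bar D^t-\eta w^tX_i/n$. The matrices $\Gamma_t$ are independent of $Z_i$. Unrolling this recursion and applying Hölder's inequality gives $\langle X_j,\bar D^t\rangle\lesssim\rho$ for $j\in S$.

By the mean value theorem, $D^{t+1}-\bar D^{t+1}$ is a matrix (11) applied to $D^t-\bar D^t$, minus
$$\frac\eta n\sum_{j\in S}R_j^t(\langle X_j,\bar D^t\rangle)X_j.$$
This vector is $\lesssim\rho^2$ by (6). Thus $D^t-\bar D^t\lesssim\rho^2$, and $\beta_j^t\lesssim\rho+\sqrt d\rho^2\lesssim\rho$. In particular,
$$\sum_{j\in S}R_j^t(\beta_j^t)X_j\lesssim n\rho^2\lesssim1.\tag{13}$$

*Step 3: the vectors $\xi_k=\Gamma_\infty^kv$.* We show by induction on $k$ that $\langle X_j,\xi_k\rangle\lesssim1$ for all $S$ and $j\in S$, with constants depending on $k$. This is clear for $k=0$. For $l<k$, Step 2 and the induction hypothesis give, on $\mathcal E$,
$$\|(\Gamma_\infty^+-\Gamma_\infty)\xi_l\|\le\frac{C\|X_i\|}n|\langle X_i,\xi_l\rangle|+C\Big(\frac1n\sum_{j\in S}(\beta_j^\infty)^2\langle X_j,\xi_l\rangle^2\Big)^{1/2}\lesssim\rho.$$
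Telescoping gives $\xi_k^+-\xi_k\lesssim\rho$. Hence $\langle X_i,\xi_k^+\rangle\lesssim1$, which is the claim for $k$.

*Step 4: convergence.* Now take $S=[n-1]$ and $i=n$. Write $W_t\rightsquigarrow0$ if $\lim_t\overline{\lim}\|W_t1_{\mathcal E}\|_p=0$ for every $p$. When $W_t\lesssim1$, interpolation shows that it suffices to check $p=2$.

Exchangeability and (6) show that $u_j^t-u_j^\infty$ and $w^t-w^\infty$ are $O(q^t)$ in $L^2$ on $\mathcal E$. By Step 1, both are $\rightsquigarrow0$. Steps 2 and 3, inequality (6) and Hölder's inequality then give
$$(\Gamma_t-\Gamma_\infty)D^\infty/\rho\rightsquigarrow0,\qquad(\Gamma_t-\Gamma_\infty)\xi_k\rightsquigarrow0\quad\text{for each }k.\tag{14}$$
From (12),
$$D^{t+1}-D^\infty=\Gamma_t(D^t-D^\infty)+(\Gamma_t-\Gamma_\infty)D^\infty-\eta(B^t-B^\infty)/n.$$
Since $n\rho=\sqrt d$, (13) implies $(B^t-B^\infty)/(n\rho)\rightsquigarrow0$. The recursion is contractive, so $(D^t-D^\infty)/\rho\rightsquigarrow0$. Exchangeability, (6) and Step 2 now give $(\beta_j^t-\beta_j^\infty)/\rho\rightsquigarrow0$.

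Boundedness of the third and fourth derivatives of $\ell$ implies
$$|R_j^t(\beta_j^t)-R_j^\infty(\beta_j^\infty)|\le C|u_j^t-u_j^\infty|(\beta_j^t)^2+C|\beta_j^t-\beta_j^\infty|\big(|\beta_j^t|+|\beta_j^\infty|\big).$$
By (6), it follows that
$$\sum_{j\in S}\big\{R_j^t(\beta_j^t)-R_j^\infty(\beta_j^\infty)\big\}X_j\rightsquigarrow0.\tag{15}$$

Put $\xi_{k,T}=\Gamma_{T-k}\cdots\Gamma_{T-1}v$, with $\xi_{0,T}=v$. By (14) and induction, $\xi_{k,T}-\xi_k\rightsquigarrow0$ as $T\to\infty$, for each $k$. Unrolling (12) gives
$$n\langle v,D^T\rangle=-\eta\sum_{k<T}\langle\xi_{k,T},B^{T-1-k}\rangle,\qquad n\langle v,D^\infty\rangle=-\eta\sum_{k\ge0}\langle\xi_k,B^\infty\rangle.$$
The vectors $\xi_{k,T}$ and $\xi_k$ are independent of $Z_n$. By (13), the $k$th terms are therefore $\lesssim q^k$, uniformly in $k$ and $T$. For fixed $k$, their difference is $\rightsquigarrow0$, by (15) and the convergence of $w^t$ and $\xi_{k,T}$. Dominated convergence and (8) prove the second assertion.

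For squared loss, $R_j^t=0$ and $\Gamma_t=\Gamma_\infty$. Interpolation between $L^2$ and $L^8$ gives $\|(w^t-w^\infty)1_{\mathcal E}\|_4\le Cq^{t/3}$. On $\mathcal E$, the two series thus differ in $L^2$ by at most $C\sum_{k<T}q^kq^{(T-1-k)/3}+Cq^T\le Cq^{T/3}$. ∎

### A.3 Diagrams

**Lemma 6.** *For every diagram, $|\tau(H)|\le C$. If $m\le d$, Algorithm 1 satisfies*
$$E\hat\tau(H)=\tau(H),\qquad\operatorname{Var}\hat\tau(H)\le\frac Cd\Big(\frac dm\Big)^{|V|}.$$

*Proof.* The output is the average of the modified tree kernel over all choices of one observation from each subset. In particular, it does not depend on the root. Unbiasedness follows from $E\langle G_e,x\rangle\langle G_e,x'\rangle=\langle x,x'\rangle/d$.

Condition on the probes $G$. Let $N_i$ be the product of the norms of the probes in the label at $i$, counted with multiplicity. The messages entering a vertex are independent of one another and of that vertex's subset. Testing against unit vectors and applying Hölder's inequality gives
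$$\|E[\mu_{i\to i'}\mid G]\|\le CN_i\prod_{l\sim i,\,l\ne i'}\|E[\mu_{l\to i}\mid G]\|.$$
Hence $|E[\hat\tau\mid G]|\le C\prod_e\|G_e\|^2$, which proves $|\tau(H)|\le C$.

This conditional mean is a quadratic form in each $G_e$. Its gradient in $G_e$ consequently has norm at most $C\|G_e\|\prod_{e'\ne e}\|G_{e'}\|^2$. The Gaussian Poincaré inequality gives $\operatorname{Var}E[\hat\tau\mid G]\le C/d$.

Given its incoming messages, an outgoing message is an average of $m$ i.i.d. vectors. Separating its mean and variance yields
$$E[\|\mu_{i\to i'}\|^2\mid G]\le CN_i^2(1+d/m)\prod_{l\sim i,\,l\ne i'}E[\|\mu_{l\to i}\|^2\mid G].$$
Apply the Efron–Stein inequality with the subsets as independent blocks, rooting the tree at each block in turn. We obtain
$$\operatorname{Var}(\hat\tau\mid G)\le\sum_i\frac{CN_i^2}m\prod_{l\sim i}E[\|\mu_{l\to i}\|^2\mid G]\le\frac Cm\Big(\frac dm\Big)^{|V|-1}\prod_e\|G_e\|^4.$$
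Taking expectations finishes the proof. ∎

**Lemma 7.** *For a fixed polynomial scheme, let $\tilde Q_n$ be the law of $W=\sqrt n\langle v,\tilde\theta^T-E\tilde\theta^T\rangle$. Then*
$$\overline{\lim}\ W_2\big(\tilde Q_n,N(0,\max\{\Psi(d/n),0\})\big)=0.$$

*Proof.* Expand $EW^k$ using (3). Each term contains $k$ centered kernels $h_H(Z_{\mathbf j})-Eh_H$. Join two kernels if they share an observation, and call the resulting connected components *clusters*. The expectation factors over clusters, and it vanishes if a cluster is a singleton.

Consider a cluster of $l$ kernels with a fixed overlap pattern. Let $F$ be the connected diagram obtained by merging their shared vertices. After expanding the centerings, each term is a product of expectations of connected diagrams whose graphs are edge-disjoint subgraphs of $F$. The sum of their cycle ranks is at most $r(F)$, because their cycle spaces are linearly independent. Lemma 6 therefore bounds the cluster's expectation by $Cd^{r(F)}$. Its total contribution, including normalization and the number of index choices, is at most
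$$Cn^{l/2}\,n^{-|E(F)|-l}\,n^{|V(F)|}\,d^{r(F)}=Cn^{1-l/2}(d/n)^{r(F)}.$$

Thus patterns with a cluster of size at least three contribute $O(n^{-1/2})$. For patterns consisting of pairs, requiring different clusters to use disjoint indices changes each count by a factor $1+O(1/n)$. Consequently $EW^2$ is bounded, and $EW^k$ differs from the $k$th moment of $N(0,EW^2)$ by $O(n^{-1/2})$.

For $k=2$, a diagram $F\in H\vee H'$ formed by merging $s$ pairs has $r(F)=r(H)+r(H')+s-1$. It contributes
$$(1+O(1/n))\Big\{(d/n)^{r(F)}\tau(F)-n^{1-s}(d/n)^{r(H)+r(H')}\tau(H)\tau(H')\Big\}.$$
There are $|V(H)||V(H')|$ matchings with $s=1$. Hence $EW^2=\Psi(d/n)+O(1/n)$.

All bounds are uniform. Along any sequence of instances with $d\to\infty$, pass to a subsequence on which $EW^2$ converges. The method of moments gives weak convergence to the corresponding, possibly degenerate, normal law. Second moments converge too, so the convergence holds in $W_2$. ∎

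### A.4 Consistency

*Proof of Theorem 1.* By Lemma 4, preceded in class (M) by Lemma 5, choose a polynomial scheme with
$$\overline{\lim}\ n\operatorname{Var}\langle v,\hat\theta_n-\tilde\theta^T\rangle\le\varepsilon^2.$$
Computing the two estimators on the same data couples their centered laws. Thus $\overline{\lim}W_2(Q_n,\tilde Q_n)\le\varepsilon$.

Let $V_*$ bound the number of vertices of the diagrams in (4). Take $c=1/(V_*+1)$ and $m=\lfloor b/V_*\rfloor$. Lemma 6 shows that each $\hat\tau$ has mean squared error $O(d^{-c})$. The $\tau$'s are bounded, so
$$E\sup_{0\le x\le\gamma}|\hat\Psi(x)-\Psi(x)|=O(d^{-c/2}).$$
Since $W_2(N(0,a),N(0,a'))\le|a-a'|^{1/2}$, Lemma 7 and the triangle inequality prove the first assertion.

For ridge regression, gradient descent is already a polynomial scheme, and its trees are paths with at most $T$ vertices. We may take $V_*=2T-1$, and Lemma 5 permits $T=O(\log(1/\varepsilon))$. ∎

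*Proof of Theorem 2.* First consider class (G). Mollification approximates a Lipschitz $\varphi$ uniformly by a regular function. By Lemma 2 and independence, $\overline{\lim}\|\langle X,\theta^t\rangle\|_p\le C\sqrt p$. Lemma 3 therefore lets us replace $\varphi$ by a polynomial, with arbitrarily small error in the risk. Having fixed that polynomial, use Lemma 4 with a sufficiently large $p$ to replace the scheme by a polynomial scheme. This also approximates the mean.

By (3) and Lemma 6,
$$E\langle v,\tilde\theta^T\rangle=\langle v,a_T\rangle+\sum_{H\in\mathcal H}(d/n)^{r(H)}\tau(H)+O(1/n).$$
The polynomial risk has a similar expansion, with a root vertex for the fresh observation that is never merged with another vertex. A resulting diagram has weight $n^{-|E|}$ and $n^{|V|-1}(1+O(1/n))$ index choices. It again contributes $(d/n)^{r(H)}\tau(H)+O(1/n)$. Estimate these finitely many diagrams as in Theorem 1. Lemma 5 extends the result to class (M).

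For class (L), let $L$ be the Lipschitz constant and put $\ell_\delta(u,y)=E\ell(u+\delta G,y)$, with $G$ standard normal. This loss belongs to class (M), and $|\ell-\ell_\delta|\le L\delta$. Adding the strong convexity inequalities for the two objectives gives, for every dataset,
$$\|\hat\theta_n-\hat\theta_{n,\delta}\|^2\le2L\delta/\lambda.$$
Both estimators have norm at most $L\sqrt M/\lambda$. Taking $\delta$ small therefore proves the first assertion. If $n\le\gamma d$, then also
$$\frac1d\sum_kW_2^2\big(Q_n(P,e_k),Q_{n,\delta}(P,e_k)\big)\le\frac ndE\|\hat\theta_n-\hat\theta_{n,\delta}\|^2\le\frac{2\gamma L\delta}\lambda.$$
Theorem 1, applied to $\ell_\delta$, proves the second assertion. ∎

### A.5 The Lower Bound

*Proof of Theorem 3.*

*Step 1: the distributions.* Among the first $d-1$ coordinates, choose $K$ disjoint blocks of size $N=\lfloor(d-1)/K\rfloor$. The unknown parameters are a sign $s$ and a sign $\nu_l$ for each coordinate in these blocks.

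To generate an observation, draw independent uniform signs $\alpha_0,\dots,\alpha_K$. For $l$ in block $t$, draw conditionally independent signs $\chi_l,\chi'_l$ with means $\alpha_{t-1}\nu_l/\sqrt N$ and $\alpha_t\nu_l/\sqrt N$. Set
$$X^{(l)}=(\chi_l+\chi'_l)/2,\qquad Y=(\alpha_0+s\alpha_K)/2.$$
The last coordinate $X^{(d)}$ is an independent uniform sign. Unused coordinates are zero.

Let $U_t$ be the unit vector with entries $\nu_l/\sqrt N$ on block $t$. Then $E[X\mid\alpha]=\sum_t(\alpha_{t-1}+\alpha_t)U_t/2$. Hoeffding's lemma, applied conditionally on $\alpha$ and then to $\alpha$, gives $Ee^{\langle a,X\rangle}\le e^{3\|a\|^2/4}$. This implies $\|\langle a,X\rangle\|_p\le2\sqrt p\|a\|$, so these laws belong to $\mathcal P_d$.

*Step 2: separation of the standard errors.* Put
$$\Omega=EXX^\top+\lambda I,\qquad\mu=EXY=(U_1+sU_K)/4,\qquad\theta_*=\Omega^{-1}\mu.$$
The residual $R=Y-\langle X,\theta_*\rangle$ satisfies
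$$ER^2=\tfrac12-\mu^\top(\Omega^{-1}+\lambda\Omega^{-2})\mu.$$

The span of the $U_t$ is invariant under $\Omega$. In this basis, $\Omega$ is tridiagonal, with diagonal $h=1+\lambda-1/(2N)$ and off-diagonal entries $1/4$. Alternating the signs of the basis vectors changes these entries to $-1/4$. The Neumann series then shows that the inverse and its square have nonnegative entries, and that the $(1,K)$ entry of the inverse is at least $h^{-1}(4h)^{-(K-1)}$. Hence the values of $ER^2$ at $s=1$ and $s=-1$ differ by at least $(4h)^{-K}$. They do not depend on $\nu$.

Let $\sigma_*(s)$ be the standard deviation of $\psi(Z)=RX^{(d)}/(1+\lambda)$. Then $\sigma_*(s)^2=ER^2/(1+\lambda)^2\le1$, so
$$|\sigma_*(1)-\sigma_*(-1)|\ge8\epsilon_K,\qquad\epsilon_K=(4+4\lambda)^{-K-2}.$$

To pass to finite $n\ge d$, let $\hat\Omega=\lambda I+n^{-1}\sum_{j<n}X_jX_j^\top$. The normal equations give
$$n\Delta\langle e_d,\hat\theta\rangle=\frac{\big(Y_n-\langle X_n,\hat\theta([n-1])\rangle\big)\,\langle X_n,\hat\Omega^{-1}e_d\rangle}{1+\langle X_n,\hat\Omega^{-1}X_n\rangle/n}.$$
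The denominator lies in $[1,1+d/(\lambda n)]$. By (5) and $\|XY\|\le\sqrt d$, both $\hat\Omega-\Omega$ and $\hat\theta([n-1])-\theta_*$ are $O(\sqrt{d/n})$ in every $L^p$. They are independent of $Z_n$. The display thus differs from $\psi(Z_n)$ by $O(\sqrt{d/n})$ in $L^2$.

Apply (8) to $\langle e_d,\hat\theta\rangle-n^{-1}\sum_j\psi(Z_j)$. For sufficiently large $A$ and $n\ge Ad$, it yields
$$|\sigma_n(P,e_d)-\sigma_*(s)|\le C\sqrt{d/n}\le\epsilon_K.\tag{16}$$

*Step 3: the subset does not reveal $s$.* Give $s$ and the $\nu_l$ independent uniform priors. For each observation, reveal all of $\chi,\chi',\alpha_0$ and $s\alpha_K$. These determine $(X,Y)$.

Form a multigraph with a source carrying sign $1$ and a sink carrying sign $s$. Add a vertex carrying $\nu_l$ for each block coordinate. For each observation, add vertices carrying its latent signs $\alpha_1,\dots,\alpha_{K-1}$. Multiply $\chi_l$ in block $1$ by $\alpha_0$, and multiply $\chi'_l$ in block $K$ by $s\alpha_K$. Each resulting $\chi_l$ or $\chi_l'$ defines an edge: it is a noisy observation $O$ of the product $W$ of two vertex signs, with conditional mean $W/\sqrt N$. The noises are independent. The revealed pairs $(\alpha_0,s\alpha_K)$ are independent of all vertex signs and edge observations.

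We use the comparison with erasures of Abbe and Boix-Adserà (2020) and Polyanskiy and Wu (2020), and include its proof. Condition on the information from all other edges. Observing $O$ increases the expected squared posterior mean of $s$ by
$$\frac{\operatorname{Cov}(s,O)^2}{\operatorname{Var}O}=\frac{N^{-1}\operatorname{Cov}(s,W)^2}{1-N^{-1}(EW)^2}\le\frac1N\frac{\operatorname{Cov}(s,W)^2}{\operatorname{Var}W},$$
with the convention $0/0=0$. The last expression is the increase obtained by revealing $W$ with probability $1/N$ and erasing it otherwise. Replace the edges one at a time. It follows that $E\{E[s\mid\text{data}]^2\}$ is at most the probability that the source and sink are connected when edges are retained independently with probability $1/N$.

A self-avoiding path from source to sink visits $k\ge K$ coordinate vertices and has $2k$ edges. There are at most $bN(4bN)^{k-1}b$ such paths. For $b\le d^{1-1/K}$, we conclude that
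$$E\{E[s\mid\text{data}]^2\}\le\frac b4\sum_{k\ge K}\Big(\frac{4b}N\Big)^k=O(d^{-1/K}).$$

Every test for $s$ therefore has error probability at least $1/2-o(1)$. Given $\hat\sigma$, choose the sign for which $\sigma_*(s)$ is nearer to it. When this test errs, (16) implies $|\hat\sigma-\sigma_n|\ge3\epsilon_K$. The Bayes risk is at least $(3/2-o(1))\epsilon_K$, which proves the theorem. ∎

*Proof of Corollary 1.* Suppose that $\liminf\log b_d/\log d\ge1$. For each $k$, the procedure of Theorem 1 with $\varepsilon=1/k$ eventually uses at most $b_d$ observations and has error at most $2/k$. Letting $k$ increase sufficiently slowly with $d$ gives consistency.

Otherwise $b_d\le d^{1-1/K}$ along a subsequence, for some $K$. The $W_2$ distance between two laws is at least the difference of their root second moments. Theorem 3 therefore rules out consistency for ridge regression.

For the last assertion, Theorem 1 gives the lower bound on the best exponent. Theorem 3, with the largest $K$ satisfying $(4+4\lambda)^{-K-2}>\varepsilon$, gives the upper bound. ∎
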